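\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\DeclareMathOperator{\QK}{QK}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\ev}{ev}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\fB}{\mathfrak B}\newcommand{\fu}{\mathfrak u}
\newcommand{\fg}{\mathfrak g}\newcommand{\sG}{\mathsf G}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\ga}{\gamma}\newcommand{\la}{\lambda}
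\newcommand{\vir}{\mathrm{vir}}\newcommand{\alg}{\mathrm{alg}}

\begin{document}

\title{The Seidel representation in symplectic quantum $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Seidel representation in the integral quantum $K$-theory of
every closed symplectic manifold $M$. It is a homomorphism from
$\pi_1(\Ham(M))$ to the group of units of $\QK(M)$, and it extends to families
of loops. This answers a question of Buch, Chaput, and Perrin, whose Seidel
classes are recovered when $M$ is a flag variety. As an application we prove an
integral form of the variational Hodge conjecture: in a smooth projective family
over $\bP^1$, parallel transport preserves the algebraic classes in topological
$K$-theory, including torsion classes.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that Hamiltonian loops define units in the quantum
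$K$-theory of any closed symplectic manifold, and we apply this to algebraic
cycles.

Let $(M,\omega)$ be a closed connected symplectic manifold. A loop $\ga$ in the
group $\Ham(M)$ defines a fibration $P_\ga\to\bP^1$ with fiber $M$. Seidel
\cite{Sei} discovered that counting holomorphic sections of $P_\ga$ gives a
homomorphism from $\pi_1(\Ham(M))$ to the units of the quantum cohomology ring.
With rational coefficients, this was extended to all $M$ in \cite{LMP,McD}.
Families of loops were studied in \cite{Sav}.

Quantum $K$-theory was defined for projective varieties by Givental and Lee
\cite{Giv,Lee}, and for symplectic manifolds by Abouzaid, McLean, and Smith
\cite{AMS2}. Buch, Chaput, and Perrin \cite{BCP} proved that certain Schubert
classes of a cominuscule flag variety behave in quantum $K$-theory like Seidel
elements, and they asked whether this has a symplectic counterpart. Their product
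formula is now known equivariantly and for all flag varieties \cite{BCP2,IKN},
and sections of algebraic fibrations with fiber $G/P$ were used in quantum
$K$-theory by Chow and Leung \cite{CL}. These results concern loops in an
algebraic group. Our first theorem answers the question for arbitrary loops on
arbitrary $M$.

For a closed manifold $Y$, let $\QK_Y(M)$ be the topological $K$-group
$K(Y\times M)$ with scalars extended to the integral Novikov ring, equipped with
the quantum product $\star$ along $M$. We write $\QK(M)$ when $Y$ is a point.

\begin{thm}[Seidel representation]\label{thm:main}
Let $(M,\omega)$ be a closed connected symplectic manifold. The spaces of
holomorphic sections of the fibrations $P_\ga$ define a group homomorphism
\[
  \cS:\pi_1(\Ham(M))\longrightarrow \QK(M)^\times .
\]
More generally, for every closed manifold $Y$ they define a homomorphism
$\cS:[Y,\Omega\Ham(M)]\to\QK_Y(M)^\times$, which is natural in $Y$.
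\end{thm}

No positivity is assumed of $M$, and no integers are inverted. In
Theorem~\ref{thm:flag} we show that, when $M$ is a flag variety, the Seidel
classes of \cite{BCP} are values of $\cS$, up to powers of the Novikov
parameter.

Invertibility over the integers has a consequence for algebraic cycles. For a
smooth complex projective variety $X$, let $K_\alg(X)\subset K(X)$ be the
subgroup generated by algebraic vector bundles. Grothendieck's variational Hodge
conjecture \cite{Gro} predicts that, in a smooth projective family, a flat
rational cohomology class that is algebraic on one fiber is algebraic on all
fibers. With integer coefficients this fails, already over open subsets of
$\bP^1$. Indeed, by Koll\'ar's examples \cite{Kol}, the class of a line on a
smooth hypersurface of suitable degree in $\bP^4$ is not algebraic on a very
general deformation. The situation is different when the base is all of $\bP^1$.

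\begin{thm}\label{thm:transport}
Let $X\to\bP^1$ be a smooth projective morphism over $\C$, and let $X_0$ and
$X_1$ be two fibers. Then parallel transport $K(X_1)\cong K(X_0)$ maps
$K_\alg(X_1)$ onto $K_\alg(X_0)$.
\end{thm}

\begin{cor}\label{cor:transport}
Let $X_0$ and $X_1$ be fibers of a smooth projective morphism of complex
varieties, over points joined by a chain of complete rational curves. Let
$\tau$ denote parallel transport along the chain.

{\rm(a)} The isomorphism $\tau:K(X_1)\to K(X_0)$ is induced by a Fourier--Mukai
functor.

{\rm(b)} If $\alpha\in H^{2p}(X_1,\Z)$ is algebraic and $p\geq1$, then
$(p-1)!\,\tau(\alpha)$ is algebraic.

{\rm(c)} The groups of integral Hodge classes of degree $4$ modulo algebraic
classes are isomorphic for $X_0$ and $X_1$. In particular, if these fibers are
threefolds, the integral Hodge conjecture holds for both or for neither.
\end{cor}

The closest precedent that we know is the observation, which goes back to Starr,
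that the theorem of Seidel and McDuff forces $X\to\bP^1$ to have a section.

The element $\cS(\ga)$ is defined as follows. We push the $K$-theoretic virtual
classes of the spaces of stable sections of $P_\ga$ forward to one fiber, and
then apply the inverse of Givental's quantum metric. Multiplicativity is proved
by letting $\bP^1$ degenerate to a nodal curve. Chains of spheres then form in
the fiber over the node, and the inclusion--exclusion argument of \cite{Giv}
turns their contribution into the inverse metric.

We carry this out with the global Kuranishi charts of \cite{AMS1,AMS2,HS}. Such
charts for spaces of sections were used in \cite{AMS1} to prove an additive
splitting of the generalized cohomology of $P_\ga$. The charts are only
fibrewise smooth over a manifold of curves. Instead of smoothing them, we embed
them fibrewise, so that every identity between boundary divisors can be pulled
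back from a complex manifold. Our ring $\QK(M)$ is built from the same charts as
the ring of \cite{AMS2}, but we define it in full and prove the properties that
we need. The analytic input is quoted as Theorem~\ref{thm:analysis}.

For Theorem~\ref{thm:transport} we write $X=P_\ga$. Sections of $X$ define an
algebraic correspondence from $X_1$ to $X_0$. After the metric correction, this
correspondence is parallel transport followed by multiplication by $\cS(\ga)$.
Theorem~\ref{thm:main} lets us cancel the second factor, although the fibration
$P_{\ga^{-1}}$ which provides the inverse need not be algebraic.

Section~\ref{sec:prelim} introduces our notation, and Section~\ref{sec:seidel}
deduces Theorem~\ref{thm:main} from a gluing formula. Flag varieties are treated
in Section~\ref{sec:flag}, and Theorem~\ref{thm:transport} is proved in
Section~\ref{sec:transport}. The technical work occupies the last three
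sections. Section~\ref{sec:gysin} constructs the virtual Gysin maps,
Section~\ref{sec:glue} proves the gluing formula, and Section~\ref{sec:alg} shows
that these maps preserve algebraic classes.

\section{Hamiltonian fibrations}\label{sec:prelim}

\subsection{Coefficients}
We write $K=K^0$ for topological complex $K$-theory. Given an abelian group $A$,
let $A_\Lambda$ be the group of series $\sum_{\la\in\R}a_\la q^\la$ with
$a_\la\in A$, such that for each $c$ only finitely many $a_\la$ with $\la\le c$
are non-zero. Then $\Lambda=\Z_\Lambda$ is the integral Novikov ring, and
$A_\Lambda=A\otimes\Lambda$ when $A$ is finitely generated. Fix a closed manifold
$Y$ and set $\QK_Y(M)=K(Y\times M)_\Lambda$.

\subsection{Clutching}
A \emph{Hamiltonian fibration} $\pi:P\to B$ is a smooth bundle with fiber $M$ and
structure group $\Ham(M)$. Its \emph{coupling class} is the unique class
$u\in H^2(P,\R)$ that extends $[\omega]$ and satisfies $\pi_*(u^{n+1})=0$, where
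$\dim M=2n$. It is natural under pullback. A symplectic fibration over $S^2$ is
Hamiltonian if $[\omega]$ extends to its total space. See \cite{LMP} and
\cite[Ch.~6]{MS} for these facts.

Let $\ga:Y\to\Omega\Ham(M)$ be a smooth family of based loops, and let
$z_0,\dots,z_k\in\bP^1$ be distinct points. Choose a disc $\{|\zeta|\leq1\}$ in
$\bP^1$ that avoids these points. Define $P_\ga\to Y\times\bP^1$ by gluing the
trivial bundles outside and inside the disc, so that over
$(y,\zeta=e^{2\pi i\theta})$ the point $x$ outside is identified with
$\ga(y,\theta)^{-1}x$ inside. The restriction of $P_\ga$ to each
$Y\times\{z_i\}$ is identified with $Y\times M$. Up to isomorphism, these data
depend only on the homotopy class of $\ga$. Clutching by $\ga$ and $\ga'$ along
two disjoint discs gives $P_{\ga\ga'}$.

\subsection{Stable sections}
Let $\Sigma$ be a K\"ahler manifold and $P\to Y\times\Sigma$ a Hamiltonian
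fibration. A smooth family $J=(J_y)$ of almost complex structures on the
manifolds $P_y$, for $y\in Y$, is \emph{admissible} if $P_y\to\Sigma$ is
holomorphic and $\omega$ tames $J_y$ on each fiber. Admissible families form a
non-empty connected space. Over any compact subset of $\Sigma$, each $J_y$ is
tamed by a symplectic form whose class is $u$ plus a large multiple of the
K\"ahler class of $\Sigma$. Gromov compactness therefore applies.

A \emph{stable section} of $P_\ga$ is a point $y\in Y$ together with a stable
$J_y$-holomorphic map $f:(C,x_0,\dots,x_k)\to (P_\ga)_y$ of genus zero, whose
projection to $\bP^1$ has degree one and sends $x_i$ to $z_i$. Its \emph{energy}
is $\int_Cf^*u$. Let $\cM_\la$ be the space of stable sections of energy $\la$,
with evaluation maps $\ev_i:\cM_\la\to Y\times M$. For each $c$, the union of the
spaces $\cM_\la$ with $\la\le c$ is compact.

\subsection{Quantum $K$-theory}
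In Section~\ref{sec:gysin} we construct a virtual Gysin map $\ev_{0!}^\vir$ for
each $\cM_\la$, and for each space $Y\times\Mb_{0,2}(M,\la)$ of two-pointed stable
maps of area $\la>0$. For $a,a_i\in K(Y\times M)$ set
\[
 Z(\ga;a_1,\dots,a_k)=\sum_\la q^\la\,
   \ev_{0!}^\vir\Big(\prod_{i=1}^k\ev_i^*a_i\Big),\qquad
 g(a)=\sum_{\la>0}q^\la\,\ev_{0!}^\vir(\ev_1^*a),
\]
using the first spaces for $Z$ and the second for $g$. We use $Z$ for $k\le2$,
and also for $k=3$ when $\ga=1$ is constant. Both operators extend to $\QK_Y(M)$
by linearity over $\Lambda$. The \emph{quantum metric} $\sG=1+g$ has inverse
$\sum_{p\ge0}(-g)^p$. Define
\begin{equation}\label{eq:def}
  a\star b=\sG^{-1}Z(1;a,b) \qquad\text{and}\qquad \cS(\ga)=\sG^{-1}Z(\ga).
\end{equation}

The next result is proved in Section~\ref{sec:alg}. Here $T^vP$ denotes the
vertical tangent bundle.

\begin{prop}\label{prop:alg}
Let $Y$ be a point. Let $P\to\Sigma$ be smooth and projective with its complex
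structure, where $\Sigma$ is $\bP^1$ or a point, and let $\cM$ be one of the above
spaces of stable sections or stable maps. Let $\xi$ be a product of pullbacks of
algebraic classes by evaluation maps.

{\rm(a)} If $H^1(C,f^*T^vP)=0$ at all points of $\cM$, then $\ev_{0!}^\vir(\xi)$
is the direct image of $\xi$ in algebraic $K$-theory.

{\rm(b)} If $\omega$ is the Fubini--Study form of an embedding
$P\subset\bP^N\times\Sigma$ over $\Sigma$, then $\ev_{0!}^\vir(\xi)$ is
algebraic.
\end{prop}

\section{The Seidel representation}\label{sec:seidel}

The following theorem is proved in Section~\ref{sec:glue}.

\begin{thm}\label{thm:glue}
{\rm(a)} The operators $Z$ and $g$ are independent of $J$ and of the points
$z_i$. They depend only on the homotopy class of $\ga$, and they commute with
pullback along smooth maps $Y'\to Y$.

{\rm(b)} Let $\mathbf a$ be a list of at most one class and $\mathbf b$ a list of
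at most two classes. If there are three classes in total, assume that
$\ga=\ga'=1$. Then
\[
  Z(\ga\ga';\mathbf a,\mathbf b)
  =Z\big(\ga;\mathbf a,\,\sG^{-1}Z(\ga';\mathbf b)\big).
\]

{\rm(c)} For $a,b\in K(Y\times M)$ we have $Z(1;a,1)=\sG(a)$. The series $Z(1)-1$
and $Z(1;a,b)-ab$ contain only positive powers of $q$.
\end{thm}

\begin{cor}\label{cor:ring}
The product $\star$ makes $\QK_Y(M)$ a commutative associative
$\Lambda$-algebra with unit $1$. For all $\ga$ and $a$ we have
$\sG^{-1}Z(\ga;a)=\cS(\ga)\star a$.
\end{cor}
\begin{proof}
Since the points $z_i$ may be permuted, $Z$ is symmetric in its inputs by part
(a). Part (b) gives $\sG^{-1}Z(1;a,b,c)=a\star(b\star c)$, which proves
associativity, and part (c) gives $a\star1=a$. Finally, part (b) for the pair of
loops $(1,\ga)$, with $\mathbf b$ empty, states that
$Z(\ga;a)=Z(1;a,\cS(\ga))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
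Taking both lists empty in Theorem~\ref{thm:glue}(b), we obtain
\[
  \cS(\ga\ga')=\sG^{-1}Z(\ga;\cS(\ga'))=\cS(\ga)\star\cS(\ga').
\]
In particular $\cS(1)$ is idempotent. By Theorem~\ref{thm:glue}(c), the series
$\cS(1)-1$ contains only positive powers of $q$, and $\star$ introduces no
negative powers. A geometric series therefore inverts $\cS(1)$, so $\cS(1)=1$.
It follows that $\cS(\ga)$ has inverse $\cS(\ga^{-1})$. Homotopy invariance and
naturality are contained in Theorem~\ref{thm:glue}(a).
\end{proof}

\section{Seidel classes of flag varieties}\label{sec:flag}

Let $X=G/P_X$ be a flag variety of an adjoint semisimple group, with a K\"ahler
form that is invariant under a maximal compact subgroup. By
Proposition~\ref{prop:alg}(a), $\QK(X)$ is the ring of Givental and Lee, with
$q^d$ specialized to $q^{\omega(d)}$. Let $\cO^w$ be the class of the Schubert
variety $X^w=\overline{B^-w.P_X}$.

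Let $\chi:\C^*\to G$ be the fundamental coweight of a cominuscule simple root. It
defines a grading $\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1$. Let $Q\supset B^-$ be the
parabolic subgroup with Lie algebra $\fg_{-1}\oplus\fg_0$. Its unique closed
orbit in $X$ is $X^w$, where $w=w_{0,Q}\,w_0$ is the product of the longest
elements of the Weyl groups of $Q$ and $G$. The elements $w$ obtained in this way
are the non-trivial elements of the group $W^{\mathrm{comin}}$ of \cite{BCP}. The
variety $X^w$ is also the $\chi$-fixed component that attracts an open subset of
$X$ as $t\to0$.

\begin{thm}\label{thm:flag}
Let $\ga$ be the restriction of $\chi$ to the unit circle. Then
$\cS(\ga)=q^{\la_0}\,\cO^w$ for some $\la_0\in\R$.
\end{thm}
\begin{proof}
The variety $P=P_\ga$ is glued from two copies of $X\times\C$ by
$(x',\zeta)=(\chi(z)x,1/z)$. We take $z_0$ to be the point $z=0$. Each point of
$X^w$ gives a constant section, and we let $\la_0$ be its energy. The bundle
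$T^vP$ is a quotient of the pullback of $\bigoplus_j\fg_j\otimes\cO_{\bP^1}(-j)$,
so $H^1(C,f^*T^vP)=0$ for all stable sections. The spaces of stable sections are
therefore smooth proper Deligne--Mumford stacks, in which irreducible sections
are dense.

For $d\in H_2(X,\Z)$, let $\cM(d)$ be the space of one-pointed stable sections
whose class is that of a constant section plus $d$. Let $F(d)\subset\cM(d)$
consist of the constant sections through $X^w$ with a tree of spheres attached
over $z=0$. Then $F(0)=X^w$, and $F(d)=\ev_1^{-1}(X^w)\subset\Mb_{0,2}(X,d)$ for
$d\ne0$. This stack is smooth. It is connected or empty, because
$\Mb_{0,2}(X,d)$ is connected \cite{KP} and $\ev_1$ is a fibration over a simply
connected base.

Let $\C^*$ act on $P$ by $t.(x,z)=(x,tz)$. This action fixes $F(d)$ and preserves
$\ev_0$. It moves a section $x'(\zeta)$ to $\chi(t)\,x'(t\zeta)$. The action of
$Q$ on the coordinate $x'$ also extends to $P$, since $\exp(\eta)$ for
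$\eta\in\fg_{-1}$ acts in the other chart by $\exp(z\eta)$.

Consider the values $x'(0)$ of the irreducible sections in one connected
component of $\cM(d)$. Their closure is $Q$-stable, so it contains $X^w$. For a
general section, $x'(0)$ is therefore attracted to $X^w$. Then
$\chi(t)\,x'(t\zeta)$ converges to a point of $X^w$ as $t\to0$, uniformly for
bounded $\zeta$, and the limit of the section lies in $F(d)$. We conclude that a
non-empty $\cM(d)$ is connected and that $F(d)$ is its attracting fixed
component.

Let $V$ be a vector bundle on $X$. The Lefschetz formula writes the
$\C^*$-character of $\sum_i(-1)^iH^i(\cM(d),\ev_0^*V)$ as a sum over fixed
components of Euler characteristics of $\ev_0^*V/\la_{-1}(N^\vee)$, where $N$ is
the normal bundle. Each term has finite limits at $0$ and $\infty$, so the
character is constant. In one of these limits only the attracting component
survives, and it contributes the Euler characteristic of $\ev_0^*V$ on $F(d)$.
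Since the Euler pairing on $K(X)$ is perfect, we get
$\ev_{0*}[\cO_{\cM(d)}]=\ev_{0*}[\cO_{F(d)}]$. Summing over $d$ gives
$Z(\ga)=q^{\la_0}\,\sG(\cO^w)$.
\end{proof}

\begin{example}
Let $X=\bP^{n-1}$, with lines of area one, and let $\cO^1$ be the class of a
hyperplane. A generator $\ga$ of $\pi_1(\mathrm{PU}(n))=\Z/n$ has
$\cS(\ga)=q^{-1/n}\cO^1$. The relation $\ga^n=1$ becomes the familiar relation
$(\cO^1)^{\star n}=q$.
\end{example}

\section{Transport of algebraic classes}\label{sec:transport}

\begin{proof}[Proof of Theorem~\ref{thm:transport}]
Since $\bP^1$ is simply connected, we may assume that the fibers are connected.
Embed $X$ in $\bP^N\times\bP^1$ and give the fibers the Fubini--Study form. Then
$X\cong P_\ga$ for a loop $\ga$ in $\Ham(M)$, where $M=X_0$. Let $z_0$ and $z_1$
be the points below $X_0$ and $X_1$. The resulting identification
$K(X_1)=K(M)=K(X_0)$ is parallel transport. Set $A_i=K_\alg(X_i)\subset K(M)$.

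By Theorem~\ref{thm:glue}(a) we may compute each operator with a complex
structure of our choice. Using those of $X_0$ and $X_0\times\bP^1$,
Proposition~\ref{prop:alg}(b) shows that $(A_0)_\Lambda$ is preserved by
$\sG^{-1}$ and closed under $\star$. Using that of $X$, it shows that $Z(\ga)$
and $Z(\ga;a)$ belong to $(A_0)_\Lambda$ for all $a\in A_1$. By
Corollary~\ref{cor:ring} we obtain
\[
  \cS(\ga)\in(A_0)_\Lambda \qquad\text{and}\qquad
  \cS(\ga)\star a\in(A_0)_\Lambda \quad\text{for } a\in A_1.
\]
By the first inclusion, multiplication by $\cS(\ga)$ induces an endomorphism of
the finitely generated $\Lambda$-module $(K(M)/A_0)_\Lambda$. It is surjective by
Theorem~\ref{thm:main}. A surjective endomorphism of a finitely generated module
over a commutative ring is injective \cite[Thm.~2.4]{Mat}. The second inclusion
therefore gives $A_1\subset A_0$, and equality follows by symmetry.
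\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:transport}]
By normalizing the curves in the chain we may assume that the base is $\bP^1$.
For (a), apply Theorem~\ref{thm:transport} to the family $X\times X_1\to\bP^1$ and
the class of the diagonal of $X_1\times X_1$. The transported class induces
$\tau$, and it is the class of a bounded complex of algebraic vector bundles.

For (b), let $\alpha$ be the class of a cycle $\sum n_jV_j$ of codimension $p$,
and set $a=\sum n_j[\cO_{V_j}]$. Then $c_p(a)=(-1)^{p-1}(p-1)!\,\alpha$
\cite[Ex.~15.3.1]{Ful}, and $\tau(c_p(a))=c_p(\tau(a))$ is algebraic.

Part (c) follows from (b) with $p=2$, applied to $\tau$ and $\tau^{-1}$, since
$\tau$ is an isomorphism of Hodge structures \cite[Thm.~4.1.1]{Del}.
\end{proof}

\section{Virtual Gysin maps}\label{sec:gysin}

\subsection{Smooth orbifolds}\label{sec:orb}
By an orbifold we mean a quotient $\cN=N/U$ of a smooth manifold by a compact Lie
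group acting with finite stabilizers. We set $K(\cN)=K_U(N)$. A stably complex
map $p$ of orbifolds has a Gysin map $p_!$ on compactly supported $K$-theory,
defined by the Thom isomorphism and the index of transversally elliptic
operators \cite{Ati,Kaw}; see \cite[\S\S2--3]{AMS2}. We use its standard
properties. It is homotopy invariant and functorial, and it satisfies the
projection formula and transverse base change. For proper morphisms of smooth
algebraic orbifolds it agrees with the direct image of coherent sheaves. The same
statements hold for proper equivariant maps of $U$-manifolds.

Now let $\cN\to Y$ be a submersion, and let $s$ be a continuous section of a
vector bundle $E\to\cN$, with compact zero set. Suppose that $T(\cN/Y)-E$ has a
stable complex structure. For a continuous map $p:\cN\to Y\times M$ over $Y$, set
\begin{equation}\label{eq:vir}
  p_!^\vir(\xi)=p_!\big(s^*(\mathrm{Th}_E)\cdot\xi\big),
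\end{equation}
where $\mathrm{Th}_E$ is the Thom class. This is unchanged by
\emph{stabilization}, in which $\cN$ is replaced by the total space of a bundle
$E'$, and $s$ by its sum with the tautological section of $E'$. Stabilizing by
$E$ makes the bundle complex, which gives a meaning to \eqref{eq:vir} when $E$ is
real. The result depends only on a neighborhood of $s^{-1}(0)$. It is invariant
under homotopies of the data whose total zero set is compact.

\subsection{Fibrewise charts}
Let $F$ be a complex manifold on which $U$ acts holomorphically. A space $\cT$
over $F\times Y$ is \emph{fibrewise smooth} if it is locally a product of an open
subset of $F\times Y$ with $\R^m$, and the transition maps are smooth along
$\R^m$ with all derivatives continuous. Let $T^v\cT$ be its vertical tangent
bundle.

A \emph{chart} $(\cT,E,s)$ consists of a Hausdorff fibrewise smooth $U$-space
with finite stabilizers, a real $U$-vector bundle $E$ on it, a continuous
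equivariant section $s$ with compact zero set, and a stable complex structure on
$T^v\cT+TF-\fu-E$. Here $\fu$ is the Lie algebra of $U$. We freely shrink $\cT$
around $s^{-1}(0)$.

By the Peter--Weyl theorem, fibrewise smooth functions can be approximated by
$U$-finite ones. This gives an equivariant fibrewise embedding
$\cT\subset F\times Y\times V$, where $V$ is a representation of $U$. Let $\nu$ be
its fibrewise normal bundle. The inverse function theorem with parameters
identifies a neighborhood of $s^{-1}(0)$ in $\nu$ with an open subset
$N\subset F\times Y\times V$. Then $N/U$ is a smooth orbifold. It carries the
bundle $\nu\oplus E$, with the section given by the normal coordinate and $s$.
Let $p:\cT\to Y\times M$ be an invariant map over $Y$ and let $\xi\in K_U(\cT)$.
We pull both back to $N$ and define $p_!^\vir(\xi)$ by \eqref{eq:vir}.

Enlarging $V$ is a stabilization, and two embeddings into $V$ and $V'$ are
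linearly isotopic in $V\oplus V'$. Hence $p_!^\vir$ is independent of the
embedding. If $\cT\to F\times Y$ is a submersion of smooth manifolds, we can take
a smooth embedding, and $p_!^\vir$ is then given by \eqref{eq:vir} on $\cT/U$
itself.

\begin{lemma}\label{lem:charts}
{\rm(a)} The map $p_!^\vir$ commutes with base change along smooth maps
$Y'\to Y$.

{\rm(b)} Let $F'\subset F$ be a closed invariant complex submanifold. Then
$p_!^\vir(\xi\cdot[\cO_{F'}])$ is the virtual Gysin image of $\xi$ for the
restriction of the chart to $F'$.

{\rm(c)} Let $(\cT,E\oplus E',(s,s'))$ be a chart in which $E'$ is complex and
$s'$ is fibrewise smooth and fibrewise transverse to zero. Then the chart
$(s'^{-1}(0),E,s)$ has the same virtual Gysin maps.

{\rm(d)} For $j=1,2$, let $\cT_j$ be a chart over $F_j\times Y$ with a map
$p_j:\cT_j\to Y\times M$, and let $r:\cT_1\to Y\times M$ be another such map.
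Assume that $r$ is fibrewise smooth and that $p_2$ is a fibrewise submersion to
$M$. Then for the chart $\cT_1\times_{r,p_2}\cT_2$ over $F_1\times F_2\times Y$,
the image of $\xi_1\xi_2$ under $p_{1!}^\vir$ equals
$p_{1!}^\vir\big(\xi_1\cdot r^*p_{2!}^\vir(\xi_2)\big)$.
\end{lemma}
\begin{proof}
The embedding and its tubular neighborhood can be pulled back to $Y'$ or $F'$.
Since $N\to F\times Y$ is a submersion, (a) and (b) follow from transverse base
change and the projection formula.

For (c), choose a fibrewise tubular neighborhood of $s'^{-1}(0)$ in $\cT$ whose
normal coordinate is $s'$, and compose it with that of $\cT$. The two charts then
give the same orbifold. The remaining data are related by the homotopy that
scales this normal coordinate, which does not change the zero set.

For (d), the fiber product is cut out of $\cT_1\times_Y\cT_2$ by a normal
coordinate to the diagonal of $M\times M$. By (c), its Gysin map is that of the
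product chart with the class of the diagonal inserted. The product chart gives
the orbifold $\cN_1\times_Y\cN_2$, on which the formula follows from base change
and the projection formula.
\end{proof}

\subsection{Spaces of curves}
We treat three cases together. In the first two, $\Sigma$ is a point or $\bP^1$.
In the third, $\Sigma$ is the part of the universal curve
$\cX=\Mb_{0,5}\to\Mb_{0,4}$ over an open set $S$. A \emph{base curve} is a marked
nodal curve $C$ of genus zero with a holomorphic map $v:C\to\Sigma$. When
$\Sigma=\bP^1$, we require that $v$ has degree one and $v(x_i)=z_i$. In the third
case we require that $v_*[C]$ is a fiber $\cX_t$, and that the marked points map
to prescribed distinct universal sections. In all cases
$H^1(C,v^*T\Sigma)=0$. For a nodal fiber $\cX_t$, this holds because the
restriction of $T\cX$ has Euler characteristic $4$, and its sections are the
vector fields tangent to $\cX_t$ that vanish at the node.

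Let $P\to Y\times\Sigma$ be a Hamiltonian fibration with an admissible $J$,
trivialized over the images of the marked points. Let $\cM$ be the space of stable
holomorphic lifts of base curves to $P$, of a given energy. It is compact in the
first two cases. In the third it is proper over $S$, and we will only integrate
classes with a factor pulled back from the compactly supported group $K_c(S)$. All
constructions are then made over a relatively compact neighborhood of the support
of this factor.

Following Costello \cite{Cos}, we decorate each component of a base curve with a
real number, its energy, and we add energies when a node is smoothed. A
decoration is \emph{stable} if every component contracted by $v$ has non-negative
energy, which is positive when the component has fewer than three special
points. The stack of decorated base curves is \'etale over the stack of base
curves, and it is smooth (see Lemma~\ref{lem:local} for the third case). By
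compactness, $\cM$ maps to an open substack $\fB$ of stable decorated curves, in
which the number of components is bounded and the energies of all subcurves lie
in a finite set $\mathcal E$.

\begin{lemma}
We can write $\fB=[F/H]$, where $F$ is a complex manifold and $H$ is a product of
general linear groups.
\end{lemma}
\begin{proof}
By rational approximation, choose an additive map $d$ from the group generated by
$\mathcal E$ to $\Z$ that is injective on $\mathcal E$ and positive on its
positive elements. In genus zero there is a unique line bundle $L$ on the
universal curve which is trivialized along $x_0$ and has degree $3d(\la)$ on each
component of energy $\la$. For a sufficiently ample line bundle $A$ on $\Sigma$,
the bundle $L'=\omega_C(\sum x_i)\otimes L\otimes v^*A$ has positive degree on
every component. It is therefore very ample and has no higher cohomology.

Let $F$ be the bundle of bases of $H^0(C,L')$. A point of $F$ embeds $C$ in a
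projective space, so it has no automorphisms. The embedded marked curve and $v$
determine the decoration, since $d$ is injective on $\mathcal E$. Hence $F$ is a
$\C^*$-bundle over a locally closed part of a Hilbert scheme, and in particular
it is Hausdorff.
\end{proof}

\subsection{Charts for spaces of sections}
Choose any presentation $\fB=[F/H]$ as in the lemma, with universal curve
$\cC\to F$. Let $U\subset H$ be the product of unitary groups, and identify $H/U$
with $i\fu$ by the exponential map. The presentation defines complex vector
bundles on $\cM$. A choice of Hermitian metrics on them gives a continuous
equivariant map $h:\cM\times_\fB F\to H/U$. Then $\cZ=h^{-1}(0)$ is a $U$-space
with finite stabilizers, and $\cZ/U=\cM$.

At a point of $\cZ$, let $D$ be the linearized Cauchy--Riemann operator on
$f^*T^vP$. Let $D^\theta$, for $\theta\in[0,1]$, be the linear path from $D$ to its
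complex linear part. A \emph{perturbation} is a finite dimensional unitary
representation $W$ of $U$ with an equivariant complex linear map
\[
  \mu:W\to C^\infty\big(\cC\times_\Sigma P,\ \Omega^{0,1}_{\cC/F}\otimes T^vP\big).
\]
We require that its values vanish near the nodes, and that $D^\theta\oplus\mu$ is
surjective on $\cZ$ for all $\theta$. Perturbations exist by unique continuation,
compactness, and the Peter--Weyl theorem. The same argument lets us assume that
$\mu$ vanishes near the marked points, and that surjectivity still holds for
sections that vanish at these points.

Let $\cT$ be the space of tuples $(\phi,y,f,e)$, where $\phi\in F$, $y\in Y$,
$e\in W$, and $f:C_\phi\to P_y$ is a lift of $v$ with the energies prescribed by
$\phi$, such that $\bar\partial_Jf+\mu(e)=0$. We use the following form of the
gluing theorem; see \cite[App.~B]{Par}, \cite{Swa}, \cite[\S4]{AMS2}, and
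\cite{HS}.

\begin{thm}\label{thm:analysis}
Near $\cZ$, the space $\cT$ with its Gromov topology is a fibrewise smooth
$U$-space over $F\times Y$. Along $\cZ$ we have $T^v\cT=\ker(D\oplus\mu)$. The
coordinate $e$ and the evaluation of $f$ away from the nodes are fibrewise
smooth. The fibrewise smooth structure is compatible with base change and with
inclusions of targets and perturbations.
\end{thm}

The references consider all maps to the target, not only lifts of $v$. This makes
no difference. Since $\mu$ is vertical, the projection of any solution to
$\Sigma$ is holomorphic. Since $H^1(C,v^*T\Sigma)=0$, requiring this projection to
equal $v$ is a fibrewise transverse condition.

Extend $h$ continuously and equivariantly to $\cT$. The section $(e,h)$ of
$W\oplus i\fu$ has zero set $\cZ$. The path $D^\theta$ and the complex structure of
$\fu\oplus i\fu$ give a stable complex structure on
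\[
  \ker(D\oplus\mu)+TF-W-(\fu\oplus i\fu).
\]
Thus $(\cT,W\oplus i\fu,(e,h))$ is a chart. We use it to define $\ev_{0!}^\vir$.

\begin{prop}\label{prop:indep}
On classes pulled back by evaluation maps or from $S$, the map $\ev_{0!}^\vir$ is
independent of $h$, of the perturbation, and of $\fB$ and its presentation.
\end{prop}
\begin{proof}
Hermitian metrics form a convex set, as do the extensions of $h$, so different
choices of $h$ are homotopic. Two perturbations are both contained in their
direct sum. The chart for $W$ is cut out of the chart for $W\oplus W'$ by the
equation $e'=0$, so Lemma~\ref{lem:charts}(c) applies. Shrinking $\fB$ around the
image of $\cM$ only shrinks the chart.

Let $[F/H]$ and $[F'/H']$ be two presentations. By symmetry it is enough to
compare the first with the presentation $F''=F\times_\fB F'$, which has group
$H\times H'$. Pull the perturbation, the embedding, and the tubular neighborhood
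$N$ back from $F$ to $F''$. The resulting orbifold is a smooth bundle over $N/U$
with fiber $H'/U'$, and the additional metrics define a continuous section of
this bundle over $\cM$. Extend this section to $N/U$ and deform it to a smooth
one. It then identifies the bundle with a vector bundle with fiber $i\fu'$, and
the additional equation $h'$ with the tautological section. This is a
stabilization. It respects the stable complex structures, because the additional
summand $\fu'\oplus i\fu'$ of $TF''$ cancels the additional summand
$-(\fu'\oplus i\fu')$ by the identity map.
\end{proof}

\section{Degeneration of the base}\label{sec:glue}

In this section we prove Theorem~\ref{thm:glue}. Let $z_0,\dots,z_3$ be the
universal sections of $\cX\to\Mb_{0,4}$. Let $t$ be a coordinate at the boundary
point whose fiber $\cX_0=\Sigma_1\cup\Sigma_2$ has $z_0,z_1\in\Sigma_1$ and
$z_2,z_3\in\Sigma_2$. We consider the stack $\fB$ of decorated base curves in
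$\cX$, with marked points on $z_0$ and on any subset of the other sections.

A base curve over $t=0$ has one component mapping onto $\Sigma_1$ and one mapping
onto $\Sigma_2$. Call a node \emph{separating} if it lies between these two
components. Its \emph{height} is the total energy on the side of $\Sigma_1$.

\begin{lemma}\label{lem:local}
The stack $\fB$ is smooth, and $\fB\to\Mb_{0,4}$ is a submersion over the open
subset $\cM_{0,4}$. The divisor of $t$ is a reduced simple normal crossing
divisor $\sum_\la D_\la$, where $D_\la$ is the locus of curves with a separating
node of height $\la$.
\end{lemma}
\begin{proof}
Fix a point of $\fB$. Add local sections of $\cX$ through points over which $v$ is
an isomorphism, so that together with the sections in use they make $\cX$ a
family of stable four-pointed curves with \'etale classifying map. Marking their
preimages identifies $\fB$ locally with the stack of four-pointed nodal curves of
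genus zero, and $v$ with the stabilization map. This stack is smooth, and the
cross ratio is a submersion on it over $\cM_{0,4}$. Near $t=0$, the cross ratio is
a unit times the product of the smoothing parameters of the separating nodes, and
these parameters are part of a coordinate system.

It remains to see that the separating nodes of one curve have distinct heights.
The subcurve between two of them is contracted by $v$ and has no marked points.
By stability it has positive energy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glue}(a)]
Compatibility with pullback is Lemma~\ref{lem:charts}(a). A path of loops or of
admissible almost complex structures, traversed forth and back, is a family over
$Y\times S^1$. All inclusions $Y\to Y\times S^1$ at points of $S^1$ are homotopic,
so the operators agree at the two ends of the path.

For $k\leq2$, any two choices of the points $z_i$ differ by an automorphism of
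$\bP^1$. For $k=3$, use the trivial fibration over $Y\times\cX$. Let
$\delta_c\in K(\Mb_{0,4})$ be the class of a point $c\in\cM_{0,4}$. By
Lemmas~\ref{lem:local} and~\ref{lem:charts}(b), inserting $\delta_c$ computes the
operator with cross ratio $c$. The class $\delta_c$ is independent of $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glue}(b)]
Choose a disc in each of $\Sigma_1$ and $\Sigma_2$, away from the node and the
sections. Extend them to families of discs over a small disc $S$ around $t=0$.
Clutching by $\ga$ and $\ga'$ along these discs gives a Hamiltonian fibration over
$Y\times\cX|_S$. It restricts to $P_\ga$ on $\Sigma_1$, to $P_{\ga'}$ on
$\Sigma_2$, and to $P_{\ga\ga'}$ on every smooth fiber. Place the output at $z_0$,
the list $\mathbf a$ at $z_1$, and the list $\mathbf b$ at $z_2,z_3$, omitting the
sections that are not needed. Fix the total energy, and let $\xi$ be the product
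of the pulled back inputs.

Let $\delta_c\in K_c(S)$ be the class of $c\in S$. The element
$\ev_{0!}^\vir(\xi\,\delta_c)$ is independent of $c$. For $c\neq0$ it is the
corresponding coefficient of $Z(\ga\ga';\mathbf a,\mathbf b)$, by
Lemma~\ref{lem:charts}(b).

For a set $I$ of heights, write $D_I=\bigcap_{\la\in I}D_\la$. By
Lemma~\ref{lem:local} we have an exact sequence
\[
 0\to\cO_F/(t)\to\bigoplus_{|I|=1}\cO_{D_I}\to\bigoplus_{|I|=2}\cO_{D_I}\to\cdots
\]
on $F$. The pullback of $\delta_0$ therefore equals
$\sum_{I\neq\emptyset}(-1)^{|I|-1}[\cO_{D_I}]$ in equivariant $K$-theory with
supports in $\{t=0\}$. By Lemma~\ref{lem:charts}(b), the contribution of
$[\cO_{D_I}]$ is the virtual Gysin image of $\xi$ for the space
$\cM\times_\fB D_I$ over the base $D_I$.

Let $I=\{\la_0<\dots<\la_p\}$. Cutting at the corresponding nodes identifies $D_I$
with an open substack of a product of $p+2$ stacks of decorated base curves. It
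identifies $\cM\times_\fB D_I$ with the fiber product over $Y\times M$ of the
following spaces:
\begin{itemize}
\item stable sections of $P_\ga$ of energy $\la_0$, with an extra input at the
node;
\item two-pointed stable maps of area $\la_j-\la_{j-1}$ to the fiber over the
node, for $1\leq j\leq p$;
\item stable sections of $P_{\ga'}$ with the remaining energy, with output at the
node.
\end{itemize}

The proof of Proposition~\ref{prop:indep} applies over the base $D_I$. We may
therefore use the product of presentations of the factors, and the direct sum of
perturbations for the factors. Choose these so that surjectivity holds for
sections vanishing at the marked points. The evaluation maps are then fibrewise
submersions, and the chart is the fiber product of the charts of the factors. Its
stable complex structure is that of the fiber product, because the matching
conditions at the nodes are complex linear and remain transverse for all
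$D^\theta$.

By Lemma~\ref{lem:charts}(d), the contribution of $I$ is $(-1)^p$ times the
composition of the $p+2$ corresponding operators. Summing over $I$ and over the
total energy, we obtain
\[
 Z(\ga\ga';\mathbf a,\mathbf b)
 =\sum_{p\geq0}Z\big(\ga;\mathbf a,(-g)^pZ(\ga';\mathbf b)\big),
\]
as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glue}(c)]
Use a product almost complex structure. All energies are non-negative. The
sections of energy zero are constant and unobstructed, and they form a copy of
$Y\times M$. This proves the last statement.

A degree one map $v:C\to\bP^1$ with $v(x_i)=z_i$ for $i=0,1,2$ is the
stabilization map. Hence three-pointed stable sections of the trivial fibration
are the same as three-pointed stable maps to $M$. Let $\la>0$, and choose a chart
$\cT$ over $F\times Y$ for $Y\times\Mb_{0,2}(M,\la)$, whose perturbation vanishes
near the marked points. The stack of stable decorated three-pointed curves is the
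universal curve over that of two-pointed curves \cite{Cos}. It is therefore
presented by $\cC$.

Pull the perturbation back by the map that forgets $x_2$. The pullback vanishes
near all nodes. It also vanishes on any component collapsed by this map, and such
a component has energy zero, so every solution is constant on it. The resulting
chart is thus $\cT\times_F\cC$. Since the fibers of $\cC\to F$ are connected
curves of genus zero, the Gysin image of $1$ along this map is $1$. By base change
and the projection formula, the coefficient of $q^\la$ in $Z(1;a,1)$ equals that
in $g(a)$.
\end{proof}

\section{Algebraicity of virtual Gysin maps}\label{sec:alg}

We finish by proving Proposition~\ref{prop:alg}. For rational cohomology,
comparisons of symplectic and algebraic virtual classes are due to Li and Tian
\cite{LT} and to Siebert \cite{Sie}.

\begin{proof}[Proof of Proposition~\ref{prop:alg}(a)]
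We can take $W=0$. Then $\cT=\cM\times_\fB F$ is a complex manifold that submerses
to $F$, and we may choose $h$ smooth. The equation $h=0$ is transverse, and it
reduces the chart to the complex orbifold $\cM$ with the zero bundle. The claim
follows from Section~\ref{sec:orb}.
\end{proof}

For part (b), set $P'=\bP^N\times\Sigma$, where we may assume that $P\neq P'$.
Write $P$ as the zero scheme of a section $\sigma$ of a direct sum $B$ of very
ample line bundles on $P'$. The normal bundle $R$ of $P$ in $P'$ is a quotient of
$T\bP^N$, so it is globally generated. The derivative of $\sigma$ makes $R$ a
subbundle of $B|_P$.

Let $\cM'$ be the space of stable sections or stable maps of $P'$ of the same
degree as $\cM$. It is a smooth proper Deligne--Mumford stack. It carries a vector
bundle $\cB$ with fibers $H^0(C,f^*B)$, and $\cM$ is the zero locus of the section
$\hat\sigma(f)=\sigma\circ f$ of $\cB$. Over $\cM$ there is an algebraic subbundle
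$\cR\subset\cB$ with fibers $H^0(C,f^*R)$.

\begin{lemma}\label{lem:ambient}
On a neighborhood of $\cM$ in $\cM'$ there are a complex vector bundle $E$ and a
continuous complex linear map $A:\cB\to E$ with the following properties. The
restriction $A:\cR\to E|_\cM$ is an isomorphism, and $\ev_{0!}^\vir$ is given by
\eqref{eq:vir} for the section $A\hat\sigma$ of $E$.
\end{lemma}
\begin{proof}
Choose a presentation of $\fB$ and a smooth map $h$ that serve for both $\cM$ and
$\cM'$. Choose a perturbation for $P$ and extend it equivariantly to $P'$. This
gives fibrewise smooth spaces $\cT\subset\cT'$. Along $\cZ$, the operator $D$ is
the Dolbeault operator and $\mu$ takes values in $T^vP$. The snake lemma therefore
identifies the normal bundle of $\cT$ in $\cT'$ along $\cZ$ with $\cR$.

Embed $B$ smoothly in a trivial complex bundle. Sections of $f^*B$ can then be
integrated against fibrewise two-forms on $\cC$ that vanish near the nodes. A
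sufficiently large finite dimensional invariant space of such forms gives an
equivariant family of complex linear maps
\[
  I:C^\infty(C,f^*B)\to V
\]
to a unitary representation, such that $I$ is injective on $H^0(C,f^*B)$ along
$\cZ$. Choose a fibrewise smooth invariant complex subbundle
$E\subset\cT'\times V$ near $\cZ$ that is close to $I(\cR)$ along $\cZ$. Let $A$ be
$I$ followed by orthogonal projection to $E$.

The section $s'(f)=A(\sigma\circ f)$ of $E$ is fibrewise smooth and vanishes on
$\cT$. Along $\cZ$, its derivative maps the normal bundle $\cR$ isomorphically
onto $E$. Near $\cZ$ it therefore cuts out $\cT$ transversally. We now apply
Lemma~\ref{lem:charts}(c) in two ways to the chart
\[
  \big(\cT',\ W\oplus i\fu\oplus E,\ (e,h,s')\big).
\]
Imposing $s'=0$ gives the chart of $\cM$. Since $\bP^N$ is convex, the equation
$e=0$ is also fibrewise transverse, and imposing it gives the chart
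$(\cM'\times_\fB F,\,i\fu\oplus E,\,(h,s'))$. All identifications of normal
bundles are complex linear. Imposing $h=0$, as in part (a), completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:alg}(b)]
No component of $\cM'$ is contained in $\cM$, since each component is stable under
$\mathrm{PGL}_{N+1}$. By functorial resolution of singularities, there is a
projective birational morphism $\rho:\widetilde\cM\to\cM'$ from a smooth stack,
such that $\Delta=\rho^{-1}(\cM)$ is a divisor whose support has smooth components
$\Delta_j$. Then $\rho^*\hat\sigma$ is the image of the canonical section of
$\cO(\Delta)$ under an inclusion $\cO(\Delta)\subset\rho^*\cB$ of a subbundle.

We claim that $\cO(\Delta)\subset\rho^*\cR$ at every point of $\Delta$. Approach
the point along an arc $f_t$ that is not contained in $\Delta$. The fiber of
$\cO(\Delta)$ is spanned by the leading coefficient $\varphi\in H^0(C,f_0^*B)$ of
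$\sigma\circ f_t$. Near a point of $P$ we can write $\sigma=\sum n_l\sigma_l$,
where the $n_l$ are coordinates defining $P$ and the $\sigma_l$ restrict to a
frame of $R$. Thus $\sigma\circ f_t$ takes values in the subbundle spanned by the
$\sigma_l$, and $\varphi$ takes values in $R$. This proves the claim.

It follows that $A:\cO(\Delta)\to\rho^*E$ is injective near $\Delta$. Let $E'$ be
its cokernel. The restriction of $E'$ to $\Delta_j$ is isomorphic to the algebraic
vector bundle $E_j=(\rho^*\cR/\cO(\Delta))|_{\Delta_j}$. Since the section
$\rho^*(A\hat\sigma)$ lies in $\cO(\Delta)$, multiplicativity of Thom classes
gives
\[
  \rho^*(A\hat\sigma)^*(\mathrm{Th}_E)=[\cO_\Delta]\cdot\la_{-1}(E'^\vee)
\]
in $K$-theory with supports in $\Delta$. The sheaf $\cO_\Delta$ has a finite
filtration whose quotients are line bundles $L$ on the components $\Delta_j$. We
also have $\rho_!(1)=1$. By Lemma~\ref{lem:ambient} and the projection formula,
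$\ev_{0!}^\vir(\xi)$ is a finite sum of classes
\[
  (\ev_0\circ\rho|_{\Delta_j})_!\big(L\cdot\la_{-1}(E_j^\vee)\cdot\rho^*\xi\big).
\]
Each of these is the direct image of an algebraic class under a proper morphism
from a smooth algebraic orbifold, so it is algebraic.
\end{proof}

\end{document}
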